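\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\def\F{\mathbb F}
\def\Q{\mathbb Q}
\def\Rr{{\cal R}}
\def\Nn{{\cal N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title{There is a network whose coding capacity is irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finite network whose coding capacity is irrational, and another
whose coding capacity is transcendental. In the language of index coding, there
are directed graphs with irrational broadcast rate and irrational guessing
number. The proof carries a zigzag of perspectivities over from projective
geometry to random variables, where it forces a hidden sequence of entropies to
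obey Fibonacci's recurrence.
\end{abstract}

A \emph{network} is a finite acyclic directed graph in which certain nodes, the
sources, each hold a message, and certain nodes, the receivers, each demand one
of the messages. If there is only one message, the rate at which it can be
delivered is the size of a minimum cut \cite{ACLY}. For several messages no
formula is known. Our subject is the kind of number that this rate can be.

\begin{defn}
Let $\Omega$ be a finite alphabet with at least two letters. In a
\textbf{$(k,n)$ code} the messages are arbitrary elements of $\Omega^k$, each
edge carries an element of $\Omega^n$ computed from the data available at its
tail, and every receiver can recover its demand. The \textbf{coding capacity} is
the supremum of $k/n$ over all codes. Allowing only linear codes over a finite
field gives the \textbf{linear capacity}, and allowing only copying and
forwarding gives the \textbf{routing capacity}.
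\end{defn}

Cannons, Dougherty, Freiling and Zeger \cite{CDFZ} proved the following.

\begin{theorem}\label{routing}
The routing capacity of every network is rational and is attained. The coding
capacity does not depend on the alphabet.
\end{theorem}

The rationality comes from a finite linear program, and no such program is known
once coding is allowed. Dougherty, Freiling and Zeger \cite{DFZ} found a network
for which the supremum is not attained, but its capacity is $1$. To our
knowledge it has remained open whether the coding capacity, or even the linear
capacity, is always rational.

\begin{main}
There is a network whose coding capacity is irrational. Each of its messages is
demanded by exactly one receiver, and its linear capacity over every finite
field equals its coding capacity.
\end{main}

The capacity we obtain lies in $\Q(\sqrt5)$. The same construction gives a
directed graph whose broadcast rate and guessing number are irrational (for this
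form of the question, cf.~\cite{BCDRV}).

Section~\ref{games} translates the theorem into a statement about entropies, and
Section~\ref{proof} proves it. Section~\ref{generalize} produces capacities of
every algebraic degree, and a transcendental one. Section~\ref{context} relates
the proof to earlier work on information inequalities, and shows that linear
rank cones fail to be polyhedral from twelve subspaces on. The last two sections
do not depend on each other.

\section{Guessing games and entropy}\label{games}

All random variables take finitely many values. We write $H$ for entropy and $I$
for mutual information. When the variables take values in powers of an alphabet
$\Sigma$, logarithms are to base $|\Sigma|\ge2$. A tuple of such variables is
\emph{linear} over a finite field $\F$ if $\Sigma=\F^t$ for some $t$ and the
tuple is uniformly distributed on an $\F$-subspace.

\begin{defn}
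A \textbf{rule system} on a finite nonempty set $V$ of vertices is a finite list
of rules $(v,S)$, where $v\in V$ and $S\subseteq V-\{v\}$. The
\textbf{violation} of a random element $X$ of $\Sigma^V$ is
$\eps(X)=\sum H(X_v\mid X_S)$, summed over the rules. The system \textbf{has
value} $\gamma$ if
\begin{itemize}
\item[(U)] there is a constant $c\ge0$ such that $H(X)\le\gamma+c\,\eps(X)$ for
all $\Sigma$ and $X$, and
\item[(L)] over every finite field there are linear $X$ with $\eps(X)=0$ and
$H(X)$ arbitrarily close to $\gamma$.
\end{itemize}
\end{defn}

A digraph without loops is a rule system with exactly one rule for each $v$, the
set $S$ consisting of the in-neighbors of $v$. Its \emph{guessing number}
\cite{Riis} is the supremum of $\log|{\cal C}|$ over all $\Sigma$ and all sets
${\cal C}\subseteq\Sigma^V$ on which each $x_v$ is a function of $x_S$. An
\emph{index code} is a function $E$ on $\Sigma^V$ such that each $x_v$ is a
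function of $E(x)$ and $x_S$. The \emph{broadcast rate} \cite{AHLSW} is the
infimum of $\log|E(\Sigma^V)|$ over all $\Sigma$ and $E$. The connection between
these numbers and networks is well known, and we recall the part we need.

\begin{lemma}\label{network}
A digraph with value $\gamma$ has guessing number $\gamma$ and broadcast rate
$|V|-\gamma$. There is a network, with one receiver for each message, whose
coding capacity and linear capacities all equal $1/(|V|-\gamma)$.
\end{lemma}

\begin{proof}
The first claim follows from (L), and from (U) applied to the uniform
distribution on $\cal C$. Let $E$ be an index code and $X$ uniform on
$\Sigma^V$. Given any value of $E$ the violation is zero, so
$|V|-H(E)=H(X\mid E)\le\gamma$. Conversely, let ${\cal C}\subseteq(\F^t)^V$ be a
subspace supplied by (L). Two words in the same coset of $\cal C$ that agree on
$S$ agree at $v$. So the coset of $x$ is an index code, of length
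$n=|V|t-\dim{\cal C}$ over $\F$. This proves the second claim. Note that
$n\ge t$, since no nonzero word of $\cal C$ is supported on one vertex.

The network has a source $p_v$ and a receiver $q_v$ for each $v$, and two more
nodes $y,z$. Its edges are $p_v\to y$, $y\to z$, $z\to q_v$, and $p_u\to q_v$
for each in-neighbor $u$ of $v$. In a $(k,n)$ code the edge $y\to z$ carries an
index code with $\Sigma=\Omega^k$, so $n/k\ge|V|-\gamma$. The coset code above
gives a linear $(t,n)$ code, the other edges being wide enough because $n\ge t$.
Theorem~\ref{routing} takes care of the remaining alphabets.
\end{proof}

By Fano's inequality and the form of (U), the capacity stays the same if a
vanishing probability of decoding error is allowed.

\begin{defn}
An \textbf{entropy program} consists of positive integers $s_1,\dots,s_p$,
called sizes, and an integer linear combination $L$ of the joint entropies of
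variables $X_1,\dots,X_p$. It \textbf{has value} $\lambda$ if $L\le\lambda$
whenever each $X_i$ takes values in $\Sigma^{s_i}$, and over every finite field
there are linear tuples of this kind with $L$ arbitrarily close to $\lambda$.
\end{defn}

The next lemma reduces the Main Theorem to finding a program with an irrational
value. It is in the spirit of Chan and Grant \cite{CG}, and the second half of
its proof adapts a device of Dougherty and Zeger \cite{DZ}.

\begin{lemma}\label{reduce}
If an entropy program has value $\lambda$, then some digraph has value
$u+\lambda/m$, where $u$ and $m\ge1$ are integers.
\end{lemma}

\begin{proof}
We first build a rule system. Put $X=(X_1,\dots,X_p)$ and $s=\sum s_i$. Using
$H(X_P)=H(X)-H(X_{P^c}\mid X_P)$ on the positive terms of $L$, write
$$L=mH(X)-\sum_{j=1}^{\nu}g_j,\qquad g_j=H(X_{P_j}\mid X_{Q_j}),\qquad
P_j\cap Q_j=\emptyset .$$
After adding $H(X)-H(X)$ we may assume that $m\ge1$ and $P_1=\{1,\dots,p\}$.

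Take a block of $s_i$ vertices for each $X_i$. For each $j$ take further blocks
$K_j,Z_{j1},\dots,Z_{jm}$ of $s$ vertices each. Impose rules, one vertex at a
time, saying that
\begin{itemize}
\item $K_j$ is determined by each single block $Z_{jl}$,
\item $Z_{jl}$ is determined by $K_j$ and $X$,
\item $X_{P_j}$ is determined by $Z_{j1},\dots,Z_{jm}$ and $X_{Q_j}$.
\end{itemize}
Up to bounded multiples of the violation, we have
\begin{align*}
ms\ge\sum_lH(Z_{jl})&\ge mH(K_j)+H(Z_{j1},\dots,Z_{jm}\mid K_j)\\
&\ge mH(K_j)+H(X_{P_j}\mid X_{Q_j},K_j)\\
&\ge mH(K_j)+g_j-I(K_j;X)\ \ge\ mH(K_j\mid X)+g_j .
\end{align*}
To the same accuracy, the entropy of all the vertices together is at most
$H(X)+\sum_jH(K_j\mid X)\le\nu s+L/m$. This gives (U) with
$\gamma=\nu s+\lambda/m$.

For (L), let $X$ be linear with $\Sigma=\F^t$. Replacing $X$ by $m$ independent
copies, we may assume that $m$ divides each $g_jt$. Choose a linear function of
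$X$, with $g_jt$ coordinates, which together with $X_{Q_j}$ determines
$X_{P_j}$. Cut it into $m$ equal pieces. Let $K_j$ consist of $st-g_jt/m$ new
independent uniform coordinates, padded with zeros. Let $Z_{jl}$ consist of
these coordinates and the $l$th piece. All rules hold, and the total entropy is
$\nu s+L/m$.

Every vertex now has at least one rule, and it remains to remove the extra ones.
Suppose that a system on $V$ has value $\gamma$ and contains rules $(v,S_1)$ and
$(v,S_2)$. Add vertices $y,z$, and replace these two rules by
$$(v,\{y,z\}),\qquad(z,S_1\cup\{y\}),\qquad(y,S_2\cup\{z\}).$$
Repeating this step eventually produces a digraph, so it is enough to show that
the new system has value $\gamma+1$. For (L), take $X_y$ uniform and independent
of the old variables, and put $X_z=X_y+X_v$.

For (U), let $\eps$ be the violation in the new system, and put
$\eta=1-H(X_y,X_z\mid X_V)+2\eps$. Since $H(X_v\mid X_y,X_{S_1})\le\eps$,
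$$1\ge H(X_y\mid X_{S_1})\ge H(X_v\mid X_{S_1})+H(X_y\mid X_V)-\eps .$$
Also $H(X_y,X_z\mid X_V)\le H(X_y\mid X_V)+\eps$. Hence
$H(X_v\mid X_{S_1})\le\eta$, and by symmetry $H(X_v\mid X_{S_2})\le\eta$.

Let $Y$ consist of $N$ independent copies of $X_V$. The random binning argument
of Slepian and Wolf \cite{SW} gives a function $U$ of $Y_v$ with
$$H(U)\le N\eta+o(N),\qquad H(Y_v\mid Y_{S_i},U)=o(N)\quad(i=1,2),$$
since a random binning at any rate above $\eta$ serves both decoders with
probability tending to $1$. Apply (U) for the old system, over the alphabet
$\Sigma^N$, to the conditional laws of $Y$ given $U$, and average. In base
$|\Sigma|$ the result is
$$NH(X_V)-H(U)=H(Y\mid U)\le N\gamma+cN\eps+o(N).$$
So $H(X_V)\le\gamma+\eta+c\eps$, which says that
$H(X_V,X_y,X_z)\le\gamma+1+(c+2)\eps$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

The model for the proof is the argument of Anderson and Davis \cite{AD} that
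$G(3,\mathbb R^\infty)$ has no tame triangulation. They project a point back and
forth between two lines, using two centers of perspectivity in turn. The zigzag
can be made as long as one likes, and each length leaves its own trace on a
fixed set of eight points after the auxiliary points are discarded. We replace
the lines by random variables $A,B$ and the centers by random variables $C,D$.
The zigzag then produces an infinite sequence of entropies, of which only the
first belongs to the given variables. Finitely many incidences will impose a
recurrence on the whole sequence, and boundedness will single out an irrational
ratio.

For a real sequence $(r_k)_{k\ge0}$ put $\Delta^2r_k=r_k-2r_{k+1}+r_{k+2}$.

\begin{defn}
A \textbf{recurrence} on $n$ sequences $r^1,\dots,r^n$ is a finite set $\Rr$ of
triples $R=(P,Q,\sigma)$, where $P,Q\subseteq[n]=\{1,\dots,n\}$ are disjoint and
$\sigma\in\{0,1\}$. A \textbf{solution} is an $n$-tuple of sequences tending to
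$0$ such that, for all $k\ge0$, all $R\in\Rr$ and all $i$,
\begin{equation}\label{rec}
\sum_{j\in P}r^j_k=\sum_{j\in Q}r^j_{k+\sigma},\qquad\Delta^2r^i_k\ge0 .
\end{equation}
An \textbf{$e$-solution} is an $n$-tuple of bounded sequences for which each
condition in \eqref{rec} with index $k$ fails by at most $(k+1)e$.
\end{defn}

Summing twice shows that in a solution
\begin{equation}\label{sum}
r^i_k=\sum_{j\ge k}(j+1-k)\,\Delta^2r^i_j .
\end{equation}

Fix a recurrence and put $\Nn=[n]\sqcup\Rr$. Our random variables are $C$, $D$,
and a pair $A_N,B_N$ for each $N\in\Nn$. A subset of $\Nn$ used as a subscript
denotes the corresponding tuple, and we put $A=A_\Nn$ and $B=B_\Nn$. The
\textbf{defect} $\delta$ is the sum of the following nonnegative quantities.
\begin{enumerate}
\item $I(A;C)$ and $I(B;D)$.
\item $H(B_N\mid A_N,C)$, $H(A_N\mid B_N,D)$ and $H(B_N\mid A_N,D)$, for each
$N\in\Nn$.
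\item $\sum_{i=1}^nH(A_i)-H(A_{[n]})$.
\item For each $R=(P,Q,\sigma)$ in $\Rr$,
$$I(A_R;A_P),\quad I(A_R;A_Q),\quad H(A_P\mid Y_R,A_R,C),\quad
H(Y_R\mid A_P,A_R,C),$$
where $Y_R=A_Q$ if $\sigma=0$ and $Y_R=B_Q$ if $\sigma=1$.
\end{enumerate}
Thus $\delta$ is an integer linear combination of joint entropies. When it
vanishes, projection from $C$ sends $A_N$ to $B_N$, and projection from $D$
sends it back. The variable $A_R$ is the center of one more perspectivity, which
compares the two sides of $R$.

Here is the linear picture. Let $M_1,\dots,M_n$ be finite-dimensional
$\F[T]$-modules. Put $M_P=\bigoplus_{i\in P}M_i$ and $M=M_{[n]}$. For each $R$
choose a module homomorphism $\psi_R:T^\sigma M_Q\to M_P$, and define a module
homomorphism $\phi_R:M\to M_P$ by $\phi_R(a)=a_P+\psi_R(T^\sigma a_Q)$. With
$a,b$ independent and uniform in $M$, let
$$A_i=a_i,\quad B_i=b_i,\quad A_R=\phi_R(a),\quad B_R=\phi_R(b),\quad
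C=b-Ta,\quad D=b-a .$$
We call this a \emph{model}. One round trip of the zigzag is the operator $T$.

In a model the quantities (1)--(3) vanish; for instance
$B_R=\phi_R(C)+TA_R$. In (4), the second and third quantities vanish. Measured
in base $|\F|$, the first is $\dim\coker\psi_R$ and the fourth is
$\dim\ker\psi_R$. To see this, note that $C$ is independent of $a$, and that
given $C$ the variable $Y_R$ is equivalent to $T^\sigma a_Q$, which is uniform
on $T^\sigma M_Q$ and independent of $a_P$. Hence
\begin{equation}\label{modeldefect}
\delta=\sum_{R\in\Rr}(\dim\ker\psi_R+\dim\coker\psi_R).
\end{equation}
Write $J_k=\F[T]/(T^k)$, so that $TJ_k\cong J_{k-1}$.

\begin{lemma}\label{model}
Given a solution and a finite field $\F$, there are models for $t=1,2,\dots$
with $\dim M_i\le tr^i_0$ and $\dim M_i/t\to r_0^i$, in which $\delta=o(t)$ in
base $|\F|$.
\end{lemma}

\begin{proof}
Put $x^i_k=\Delta^2r^i_k$, and let $M_i$ be the direct sum over $k\ge0$ of
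$\lfloor tx^i_k\rfloor$ copies of $J_{k+1}$. The claims about $\dim M_i$ follow
from \eqref{sum} and dominated convergence.

Fix $R=(P,Q,\sigma)$. Applying $\Delta^2$ to \eqref{rec} gives
$\sum_{i\in P}x^i_k=\sum_{i\in Q}x^i_{k+\sigma}$; call this number $y_k$. The
multiplicity of $J_{k+1}$ lies between $ty_k-n$ and $ty_k$, both in $M_P$ and in
$T^\sigma M_Q$. Since $\sum(k+1)y_k<\infty$, dominated convergence shows that
these two modules have isomorphic direct summands of codimension $o(t)$. Let
$\psi_R$ identify the summands and vanish on a complement, and use
\eqref{modeldefect}.
\end{proof}

The following lemma is the heart of the proof. It says that arbitrary random
variables with small defect hide an approximate solution, even though they carry
no operator $T$.

\begin{lemma}\label{zigzag}
There is a constant $c_0$, depending only on the recurrence, with the following
property. For any random variables $A_N,B_N,C,D$ there is a
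$c_0\delta$-solution with $r^i_0=H(A_i)$ and $0\le r^i_k\le H(A_i)$.
\end{lemma}

\begin{proof}
We build a random sequence
$$A^0,\ C^1,\ B^1,\ D^1,\ A^1,\ C^2,\ B^2,\ D^2,\ A^2,\ \dots$$
Let $A^0$ have the law of $A$. Given everything drawn so far, draw $(C^k,B^k)$
from the conditional law of $(C,B)$ given $A=A^{k-1}$. Then draw $(D^k,A^k)$
from the conditional law of $(D,A)$ given $B=B^k$. Thus $(A^{k-1},C^k,B^k)$ has
the law of $(A,C,B)$, and $(B^k,D^k,A^k)$ has the law of $(B,D,A)$. The part of
the sequence starting at $A^1$ has the same law as the whole. Put
$$G_k=(C^1,D^1,\dots,C^k,D^k),\qquad r^i_k=H(A_i^k\mid G_k).$$
Then $r^i_0=H(A_i)$ and $0\le r_k^i\le H(A_i)$.

The center $C^k$ depends on its predecessors only through $A^{k-1}$, so its
mutual information with all of them together is $I(A;C)$. Likewise the mutual
information of $D^k$ with its predecessors is $I(B;D)$. By the chain rule,
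\begin{equation}\label{fresh}
I(A^j;G_l\mid G_j)\le(l-j)\delta\qquad(j\le l).
\end{equation}
Item (2) of the defect gives
\begin{equation}\label{step}
H(A_N^{j+1}\mid A_N^j,G_{j+1})\le\delta\qquad(N\in\Nn).
\end{equation}

Now fix $k$ and put $G=G_{k+1}$. Write $\approx$ for equality up to
$O((k+1)\delta)$, with constants depending only on the recurrence. By
\eqref{fresh}, $H(A^j_i\mid G)\approx r^i_j$ for $j=k$ and $j=k+1$.

Independence survives the zigzag, in the following sense. Let
$S,S'\subseteq\Nn$ satisfy $I(A_S;A_{S'})\le\delta$, and let $j,j'\le k+1$. Then
\begin{equation}\label{indep}
I(A^j_S;A^{j'}_{S'}\mid G)\approx0 .
\end{equation}
Indeed, the left side is at most
$$H(A^j_S\mid A^0_S,G)+H(A^{j'}_{S'}\mid A^0_{S'},G)
+I(A^0_S;A^0_{S'})+I(A^0;G),$$
and \eqref{step} and \eqref{fresh} bound these terms. Item (3) of the defect
gives $I(A_i;A_{[n]-\{i\}})\le\delta$. So \eqref{indep} shows that
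\begin{equation}\label{add}
H(A_P^j\mid G)\approx\sum_{i\in P}r^i_j\qquad(P\subseteq[n],\ j=k,\,k+1).
\end{equation}

Let $R=(P,Q,\sigma)$. We claim that
\begin{align*}
H(A_P^k\mid G)+H(A_R^k\mid G)&\approx H(A^k_P,A^k_R\mid G)\\
&\approx H(A^{k+\sigma}_Q,A^k_R\mid G)
\approx H(A^{k+\sigma}_Q\mid G)+H(A^k_R\mid G).
\end{align*}
The first and last steps are \eqref{indep}, using the first two quantities in
item (4). For the middle step, apply the other two quantities in item (4) to
$(A^k,C^{k+1},B^{k+1})$. They show that, given $A_R^k$ and $G$, we may exchange
$A_P^k$ for $A^k_Q$ if $\sigma=0$, and for $B_Q^{k+1}$ if $\sigma=1$, at a cost
of $O(\delta)$. In the second case $D^{k+1}$ is part of $G$, so item (2) lets us
exchange $B_Q^{k+1}$ for $A_Q^{k+1}$. This proves the claim. Cancelling
$H(A_R^k\mid G)$ and using \eqref{add}, we get
$\sum_{i\in P}r^i_k\approx\sum_{i\in Q}r^i_{k+\sigma}$.

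It remains to check convexity. Put $d_k^i=H(A_i^k\mid A_i^{k+1},G_{k+1})$.
Expanding $H(A_i^k,A_i^{k+1}\mid G)$ in both orders and using \eqref{step} gives
\begin{equation}\label{diff}
r^i_k-r^i_{k+1}\approx d^i_k .
\end{equation}
Dropping $C^1$ and $D^1$ from the conditioning in $d^i_{k+1}$ can only increase
it, and by stationarity the result is $d^i_k$. So $d^i_{k+1}\le d^i_k$, and
$\Delta^2r^i_k\ge-O((k+1)\delta)$.
\end{proof}

\begin{lemma}\label{transfer}
Fix a recurrence, positive integers $s_1,\dots,s_n$, and an integer linear form
$\ell$ in $r^1_0,\dots,r^n_0$. Consider only sequences with $0\le r^i_k\le s_i$.
Suppose that some solution has $\ell=\lambda$, and that there is a constant
$c\ge0$ such that every $e$-solution, for every $e\ge0$, has
$\ell\le\lambda+ce$. Then some digraph has value $u+\lambda/m$, where $u$ and
$m\ge1$ are integers.
\end{lemma}

\begin{proof}
Give $A_i$ the size $s_i$, and give all the other variables the size $\sum s_i$.
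Choose an integer $\Lambda\ge cc_0$ and put
$$L=\ell\bigl(H(A_1),\dots,H(A_n)\bigr)-\Lambda\delta .$$
By Lemma~\ref{zigzag}, $L\le\lambda$. The models of Lemma~\ref{model} fit these
sizes with $\Sigma=\F^t$, and for them $L\to\lambda$. So this program has value
$\lambda$, and Lemma~\ref{reduce} applies.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Consider the recurrence
\begin{equation}\label{fib}
r^2_k=r^1_{k+1},\qquad r^3_k=r^2_{k+1},\qquad r^1_k=r^2_k+r^3_k ,
\end{equation}
with all $s_i=1$ and $\ell=r^2_0$. Let $\lambda=(\sqrt5-1)/2$, so that
$\lambda+\lambda^2=1$. Then $r^i_k=\lambda^{k+i-1}$ is a solution with
$\ell=\lambda$.

In an $e$-solution we have $|r^1_{k+1}+r^1_{k+2}-r^1_k|\le5(k+1)e$. The sequence
$w_k=r^1_{k+1}-\lambda r^1_k$ is bounded and satisfies
$$w_k+\lambda w_{k+1}=\lambda\,(r^1_{k+1}+r^1_{k+2}-r^1_k).$$
Boundedness gives $w_0=\sum_k(-\lambda)^k(w_k+\lambda w_{k+1})$. Hence
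$|w_0|\le5\lambda e/(1-\lambda)^2\le22e$, and
\begin{equation}\label{golden}
|r^2_0-\lambda r^1_0|\le23e .
\end{equation}
In particular $\ell\le\lambda+23e$. By Lemma~\ref{transfer} there is a digraph
with the irrational value $\gamma=u+\lambda/m$. By Lemma~\ref{network} there is
a network of the required kind with capacity $1/(|V|-\gamma)$.
\end{proof}

\section{Generalizations}\label{generalize}

The golden ratio can be replaced in two ways. Longer recurrences give other
algebraic numbers, and the convexity condition, which we have not yet used,
gives access to transcendental ones.

Lemma~\ref{transfer} remains true if the equations in \eqref{rec} are replaced
by any finite set of equations
$$\sum_{i,j}p_{ij}\,r^i_{k+j}=0\qquad(k\ge0)$$
with finitely many integer coefficients $p_{ij}$, and $\ell$ by an integer
linear form in finitely many of the $r^i_k$. To see this, split each coefficient
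into summands $\pm1$. For each resulting term $\pm r^i_{k+j}$, and each term of
$\ell$, introduce a new sequence. Tie it to $r^i$ by a chain of $j$ shifts, or
by one equality if $j=0$, and give every new sequence the size $s_i$. Each
equation then has the form \eqref{rec}. A solution extends to the new sequences.
An $e$-solution of the enlarged recurrence restricts to an $O(e)$-solution of
the original one, and the two values of $\ell$ differ by $O(e)$.

\begin{theorem}\label{general}\hfill
\begin{enumerate}
\item For every irrational real algebraic number $\alpha$ there is a digraph
with value $q+q'\alpha$, where $q,q'\in\Q$ and $q'\ne0$.
\item There is a digraph with transcendental value.
\end{enumerate}
Consequently coding capacities, broadcast rates and guessing numbers can be
algebraic of any degree, and can be transcendental.
\end{theorem}

\begin{proof}
For the first statement, let $\lambda$ be the fractional part of $N\alpha$. If
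the integer $N$ is large, all the other conjugates of $\lambda$ have modulus
greater than $1$. Write the minimal polynomial of $\lambda$, with integer
coefficients, as $\sum p_jz^j=(z-\lambda)g(z)$. Use a single sequence of size
$1$, the equation $\sum p_jr_{k+j}=0$, and $\ell=r_1$. The sequence
$r_k=\lambda^k$ is a solution. The Taylor coefficients $h_k$ of $1/g$ decay
exponentially, and every bounded sequence satisfies
$$r_1-\lambda r_0=\sum_kh_k\sum_jp_jr_{k+j}.$$
For an $e$-solution the right side is $O(e)$, so Lemma~\ref{transfer} applies.

For the second statement we use Kempner's theorem \cite{Ke} that
$\sum_{j\ge0}b^{-2^j}$ is transcendental for every integer $b\ge2$. Let $m$
range over the numbers $2^j-1$ with $j\ge0$. The intervals $[m,2m]$ partition
the nonnegative integers, and
$$\tau=\sum_m16^{-m}=16\sum_{j\ge0}16^{-2^j}$$
is a transcendental number less than $3/2$.

Take two sequences $f,g$ of size $1$, and six more sequences whose second
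differences we call $u,b,w,x,y,z$. Impose the equations
\begin{gather*}
2f_{k+1}=f_k,\qquad4g_{k+1}=g_k,\qquad2w_k=2b_k+w_{k+1},\\
x_k=u_k-g_k,\qquad y_k=u_{k+1}-u_k+b_k,\qquad z_k=b_k-2u_k+f_k ,
\end{gather*}
and let $\ell=3g_0-w_0$. Convexity says that $u,b,w,x,y,z$ are nonnegative.

To get a solution, put $f_k=2^{-k}$ and $g_k=4^{-k}$. On $[m,2m]$ put
$u_k=4^{-m}$, with $b_{2m}=4^{-m}$ and $b_k=0$ for $k<2m$. Put
$w_k=\sum_{j\ge0}2^{-j}b_{k+j}$, and define $x,y,z$ by the equations. These six
sequences are nonnegative and $O(2^{-k})$. Formula \eqref{sum} therefore
produces sequences tending to $0$ which have them as second differences, and we
choose the six sizes large enough to bound these. Here $w_0=\tau$, so
$\ell=3-\tau$.

Now take an $e$-solution. The first three equations and boundedness give
\begin{gather*}
f_k=2^{-k}f_0+O((k+1)e),\qquad g_k=4^{-k}g_0+O((k+1)e),\\
w_0=\sum_k2^{-k}b_k+O(e).
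\end{gather*}
Up to errors $O((m+1)^2e)$, the other three equations and convexity give
$$b_{2m}\ge2u_{2m}-f_{2m}\ge2g_m-f_{2m}-2\sum_{k=m}^{2m-1}b_k .$$
Multiply by $4^{-m}$. Since $2\cdot4^{-m}\le2^{-k}$ for $k<2m$, and
$b_k\ge-(k+1)e$, we obtain
$$\sum_{k=m}^{2m}2^{-k}b_k\ge16^{-m}(2g_0-f_0)-O\bigl(2^{-m}(m+1)^2e\bigr).$$
Summing over $m$ yields $w_0\ge\tau(2g_0-f_0)-O(e)$. Therefore
$$\ell\le(3-2\tau)g_0+\tau f_0+O(e)\le3-\tau+O(e),$$
and Lemma~\ref{transfer} applies with $\lambda=3-\tau$.

The last sentence of the theorem follows from Lemma~\ref{network}.
\end{proof}

\section{Capacities and information inequalities}\label{context}

For the recurrence \eqref{fib} there are fourteen random variables. By
Lemma~\ref{zigzag} and \eqref{golden}, they always satisfy
$$\Bigl|H(A_2)-\frac{\sqrt5-1}{2}\,H(A_1)\Bigr|\le23c_0\,\delta .$$
By Lemma~\ref{model}, no other number can replace $(\sqrt5-1)/2$, whatever
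constant is put on the right. The Main Theorem is the operational form of this
information inequality.

Gluing conditionally independent copies, as in Lemma~\ref{zigzag}, goes back to
Zhang and Yeung \cite{ZY}. Mat\'u\v s \cite{Ma} iterated their method to show
that the closed cone of entropy vectors is not polyhedral, and through \cite{CG}
this gives capacity regions that are not polyhedral. Such results do not decide
our question, since a convex set with infinitely many faces can have a rational
maximum in every rational direction. Encodings of algebra by incidences among
subspaces or random variables underlie the undecidability theorems of K\"uhne
and Yashfe \cite{KY}, Li \cite{Li} and Yashfe \cite{Ya}. The use of an
independent key, such as $A_R$, to compare two distributions is familiar from
that work. That finitely many algebraic relations can produce an irrational
normalized dimension is known from the Atiyah problem \cite{Au,Gr}.

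What a capacity requires in addition is a bound that holds for all random
variables and is \emph{linear} in the defect. We have one because the unwanted
roots of our recurrences lie outside the unit circle. A repeated root on the
circle destroys the linear bound, and this too has a consequence.

The \emph{linear rank cone} of $N$ subspaces over a field is the closed cone
spanned by the vectors $(\dim\sum_{i\in S}V_i)_{S\subseteq[N]}$, where
$V_1,\dots,V_N$ are finite-dimensional subspaces of a vector space. It is
polyhedral for $N\le5$ \cite{DFZ5}, and was recently shown not to be polyhedral
for $N\ge20$ \cite{LR}. We lower the second bound. The last step of the proof is
the argument used for entropies by Kaced and Romashchenko \cite{KR}.

\begin{theorem}
For $N\ge12$ the linear rank cone is not polyhedral, over any one field or over
all fields together.
\end{theorem}

\begin{proof}
Projections of polyhedral cones are polyhedral, so let $N=12$. Use the twelve
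variables of the recurrence
$$r^3_k=r^1_k,\qquad r^3_k=r^1_{k+1}+r^2_{k+1},$$
and put $\delta'=\delta+H(A_2\mid B_2,C)$. In the proof of Lemma~\ref{zigzag} we
then have $d^2_k\le H(A_2\mid B_2,C)+H(B_2\mid A_2,D)\le\delta'$. By
\eqref{diff}, $r^2_k$ differs from $H(A_2)$ by at most a multiple of $\delta'$
depending on $k$. Summing the recurrence over $k<m$ gives constants $c_m$ with
$$mH(A_2)\le H(A_1)+c_m\delta' .$$
A matroid representable over a field is representable over some finite field
\cite{Ra}. So every rank vector is a multiple of an entropy vector, and these
inequalities hold on the linear rank cone. Letting $m$ grow, we see that
$\delta'=0$ implies $H(A_2)=0$ on that cone. If the cone had finitely many
generators, there would be a constant $c$ with $H(A_2)\le c\delta'$ on each of
them, and hence on the whole cone.

Now take the model with $M_1=M_3=J_1\oplus\dots\oplus J_{m-1}$ and $M_2=J_m$. It
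makes sense over any field if each variable is read as a space of linear forms
in $(a,b)$. Both maps $\psi_R$ can be chosen to be isomorphisms, so $\delta=0$
by \eqref{modeldefect}. Then $\delta'=\dim\ker(T|_{J_m})=1$, while $H(A_2)=m$.
For $m>c$ this is a contradiction.
\end{proof}

The networks of the Main Theorem and Theorem~\ref{general} can be written down
by following the proofs, but they are large, and we have not tried to make them
small. We do not know whether an undirected graph can have an irrational
guessing number.

\end{document}
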